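\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbt}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\allowdisplaybreaks

\begin{document}

\title[Blow-up in non-star-shaped domains]{Finite-time blow-up for cubic and quintic Schr\"odinger equations in non-star-shaped domains}
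\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite-time blow-up for the focusing nonlinear Schr\"odinger equation in a bounded domain with the Dirichlet condition. We consider the mass-supercritical exponents $p=1+4/m$ with $m$ an integer. They include the quintic equation in two dimensions and the cubic and quintic equations in three dimensions. In a star-shaped domain, negative energy forces blow-up by a theorem of Kavian. We replace star-shapedness by a sign condition on a single vector field. Under this condition, every solution whose energy lies below a level depending only on its mass has a finite lifespan. No symmetry or smallness is assumed. The result covers the quintic equation in every smooth simply connected planar domain, and the cubic equation in every smooth simply connected mean convex domain of $\bbr^3$. The proof uses a time-dependent virial multiplier, assembled scale by scale from optimal transport potentials. We also show that no such criterion holds on all compact manifolds. For each of these exponents, there are metrics on the torus, arbitrarily close to the flat one, which carry standing waves of bounded mass and arbitrarily negative energy.
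\end{abstract}

\subjclass[2020]{35Q55, 35B44, 49Q22}
\keywords{Blow-up, non-star-shaped domain, nonlinear Schr\"odinger equation, optimal transport, standing wave, virial identity}
\maketitle

\section{Introduction}\label{sec:1}
Wave collapse occurs in laser beams, in Langmuir turbulence and in attractive Bose--Einstein condensates \cite{SS,Za}. A basic mathematical problem is to recognize from the initial state that collapse will take place. The standard model is the focusing nonlinear Schr\"odinger (NLS) equation, for which the classical test is the sign of the energy. In this paper, we study this test in a bounded container, where the shape of the wall matters.

We begin with the model. Let $\Omega\subset\bbr^d$, $d\ge2$, be a smooth bounded domain with outer unit normal $\nu$. We consider
\begin{equation}\label{A-1}
\begin{cases}
i\partial_tu+\Delta u+|u|^{p-1}u=0,& t>0,\ x\in\Omega,\\
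u|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0.
\end{cases}
\end{equation}
The mass, the two parts of the energy, and the energy are
\[
M=\int_\Omega|u|^2,\quad K=\int_\Omega|\nabla u|^2,\quad P=\int_\Omega|u|^{p+1},\quad E=\frac K2-\frac P{p+1}.
\]
\begin{definition}[Energy solution]\label{D1.1}
A function $u\in C([0,T);H^1_0\cap L^{p+1})$ is an energy solution to \eqref{A-1} on $[0,T)$ if it solves \eqref{A-1} in distributions, $|u|^p\in L^1_{\rm loc}([0,T);L^2)$, and $E(u(t))\le E(u_0)$ for all $t$.
\end{definition}
For $d=2$, and for $d=p=3$, the integrability conditions follow from the Sobolev embedding.

In $\bbr^d$, negative energy forces blow-up for $p\ge1+4/d$ if the datum has finite variance \cite{Gl}, and in a range of exponents if it is radial \cite{OT}. These side conditions were recently removed by Yang \cite{Ya} for the cubic equation in $\bbr^3$, by B.~Liu and Yang \cite{LY} for $1+4/d<p\le1+4/(d-1)$, and by X.~Liu \cite{Li} for $p=1+4/d$. In a domain, the virial identity contains the boundary term $-\int_{\partial\Omega}(x\cdot\nu)|\partial_\nu u|^2$. It has the right sign when $\Omega$ is star-shaped, and Kavian \cite{Ka} proved blow-up in that case. Without star-shapedness, the known criteria concern special geometries \cite{Ka,La}. Particular blowing-up solutions can also be constructed \cite{BGT,Go}, but this gives no test for general data.

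The sign of the energy alone cannot decide the question in a general domain. For instance, the radial cubic equation in a spherical shell is essentially one-dimensional, and it has global solutions of negative energy. The natural formulation lets the energy level depend on the mass.
\begin{definition}[Mass--energy criterion]\label{D1.2}
The mass--energy criterion holds if for every $M_0>0$ there is $E_0>0$ such that no global energy solution has $M(u_0)\le M_0$ and $E(u_0)\le-E_0$.
\end{definition}
We study the exponents
\begin{equation}\label{A-2}
p=1+\frac4m,\qquad m\in\{1,\ldots,d-1\}.
\end{equation}
They are mass-supercritical, and they include $(d,p)=(2,5)$, $(3,3)$ and $(3,5)$. For these exponents, a wave concentrated along a surface of dimension $d-m$ obeys a mass-critical equation in the normal directions. It can therefore have an arbitrarily large gradient at bounded mass. We ask the following two questions.
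\begin{itemize}
\item (Q1): Does the mass--energy criterion hold for \eqref{A-2} in a large class of domains which are not star-shaped?
\item (Q2): Does it hold on every compact manifold, with no geometric assumption?
\end{itemize}

We obtain two results. First, we answer (Q1) affirmatively. Suppose that some vector field $h$ satisfies $h\cdot\nu\ge0$ on $\partial\Omega$, and that the $d-m$ smallest eigenvalues of its symmetric gradient have a positive sum. We prove that every energy solution on $[0,T)$ satisfies
\[
E(u_0)\le-C(1+M)^{6(m+2)}\quad\Longrightarrow\quad T\le C\sqrt{M/|E(u_0)|}.
\]
Such a field exists in every simply connected planar domain and in every simply connected mean convex domain of $\bbr^3$. See Theorem \ref{T3.2} and Corollary \ref{C3.1}.

Second, we answer (Q2) negatively. On suitable tori, we construct standing waves of frequency $\omega\to\infty$ with bounded mass and $E\asymp-(\log\omega)^2$. See Theorem \ref{T3.3}.

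The main new ingredient is the multiplier used for (Q1). We add to $h$ a time-dependent gradient field of very small amplitude, so that the boundary term keeps its sign. Wherever the mass concentrates, this field raises $m$ eigenvalues of the symmetric gradient almost to one. No eigenvalue is raised much above one. The remaining $d-m$ directions then supply the strict inequality needed for blow-up.

The paper is arranged as follows. Section \ref{sec:2} contains the virial inequality and elementary estimates. Section \ref{sec:3} describes the framework, earlier results and the main theorems. Section \ref{sec:4} proves the blow-up criterion, and Section \ref{sec:5} constructs the standing waves. Section \ref{sec:6} gives a summary and open problems. Appendices \ref{app-A} and \ref{app-B} prove Lemma \ref{L2.4} and Proposition \ref{P3.1}.

\medskip
\noindent\textbf{Gallery of Notations:} Functions in $H^1_0(\Omega)$ are extended by zero to $\bbr^d$. We put $\rho=|u|^2$, $J=\im(\bar u\nabla u)$ and $S_\xi=\frac12(\nabla\xi+\nabla\xi^{\top})$. Matrices carry the operator norm and the order of quadratic forms. The upper right Dini derivative is $D^+$. The constants $C,c>0$ may change from line to line, and $F\asymp G$ means $cG\le F\le CG$.

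\section{Preliminaries}\label{sec:2}
In this section, we collect the estimates which do not depend on the shape of $\Omega$.

\subsection{Conservation law and virial inequality}
For a smooth vector field $\xi$ on $\overline\Omega$, we set
\[
\cV_\xi(u):=2\re\int S_\xi\nabla u\cdot\nabla\bar u+\int\nabla\dv\xi\cdot\re(\bar u\nabla u)-\frac{p-1}{p+1}\int(\dv\xi)|u|^{p+1}.
\]
\begin{lemma}\label{L2.1}
Let $u$ be an energy solution and $0\le t<t'<T$.
\begin{enumerate}
\item For every Lipschitz function $f$, we have $\frac{\mathrm d}{\mathrm dt}\int f\rho=2\int\nabla f\cdot J$. In particular, $M$ is conserved.
\item If $\xi\cdot\nu\ge0$ on $\partial\Omega$, then
\[
\int\xi\cdot J(t')-\int\xi\cdot J(t)\le\int_t^{t'}\cV_\xi(u(s))\dd s.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $u\in W^{1,1}_{\rm loc}([0,T);H^{-1})$, we may pair the equation with $fu\in H_0^1$.

(2) Put $F=|u|^{p-1}u$. Let $v$ and $G$ be the images of $u$ and $F$ under $(1-\eta\Delta)^{-1}$, with the Dirichlet condition. Then $v\in C(H^2)\cap W^{1,1}_{\rm loc}(H^1_0)$ and $i\partial_tv+\Delta v+G=0$. The operator $Z=\xi\cdot\nabla+\frac12\dv\xi$ is skew-symmetric on $H^1_0$, so
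\[
\frac{\mathrm d}{\mathrm dt}\im\int\bar vZv=-2\re\int(\Delta\bar v+\bar G)Zv.
\]
Integration by parts gives
\begin{align*}
-2\re\int\Delta\bar v\,Zv={}&2\re\int S_\xi\nabla v\cdot\nabla\bar v+\int\nabla\dv\xi\cdot\re(\bar v\nabla v)\\
&-\int_{\partial\Omega}(\xi\cdot\nu)|\partial_\nu v|^2.
\end{align*}
We drop the boundary term, integrate in time and let $\eta\to0$. On compact time intervals, $v\to u$ in $C(H_0^1)$ and $G\to F$ in $L^1(L^2)$. Finally, $|u|^{p+1}\in W^{1,1}_0$ for almost every time, so $-2\re\int\bar FZu=-\frac{p-1}{p+1}\int(\dv\xi)|u|^{p+1}$.
\end{proof}

\subsection{Two estimates for Sobolev functions}
The first estimate shows that little potential energy lies where the mass is diffuse. It uses Hedberg's argument \cite{He}.
\begin{lemma}\label{L2.2}
Assume \eqref{A-2}. Let $u\in H^1_0(\Omega)$, $0<\varrho_0\le1$ and
\[
\cN:=\Big\{x\in\Omega:\ \int_{B(x,\varrho)}|u|^2\le\varrho^{d-m+1/3}\ \text{ for all }0<\varrho\le\varrho_0\Big\}.
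\]
Then $\int_{\cN}|u|^{p+1}\le\eps K+C_\eps\varrho_0^{-(m+2)}$ for every $\eps>0$.
\end{lemma}
\begin{proof}
Let $g$ be the maximal function of $|\nabla u|$, and let $m_1=m-\frac13$. For almost every $x$, the value $u(x)$ differs from the average of $u$ on $B(x,\varrho)$ by at most $C\varrho g(x)$. Hence, almost everywhere on $\cN$,
\[
|u|\le C(\varrho g+\varrho^{-m_1/2}),\qquad0<\varrho\le\varrho_0.
\]
Choosing $\varrho=\min\{\varrho_0,g^{-2/(2+m_1)}\}$ gives $|u|\le Cg^{m_1/(2+m_1)}+C\varrho_0^{-m/2}$. Since $p+1=2(m+2)/m$, we have $(p+1)m_1/(2+m_1)<2$. Young's inequality and $\|g\|_2^2\le CK$ finish the proof.
\end{proof}
The second estimate is a simple case of Dorronsoro's theorem \cite{Do}. Let $\beta(z,R)$ be the distance in $L^2(B(z,2R))$ from $u$ to the complex affine functions.
\begin{lemma}\label{L2.3}
If $R_{j+1}\le R_j/2$ for all $j$, then
\[
\sum_jR_j^{-2}\sum_{z\in(R_j/d)\bbz^d}\beta(z,R_j)^2\le CK.
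\]
\end{lemma}
\begin{proof}
Let $v_j$ be the part of $u$ with frequencies $|k|\le1/R_j$. By the Poincar\'e inequality and bounded overlap,
\[
\sum_z\beta(z,R_j)^2\le C\|u-v_j\|_2^2+CR_j^4\|D^2v_j\|_2^2.
\]
Now use Plancherel's theorem and $\sum_j\min\{R_j^{-2},R_j^2|k|^4\}\le C|k|^2$.
\end{proof}

\subsection{Transport potentials}
We use a regularized dual problem of semi-discrete optimal transport, in the spirit of \cite{AHA}. Fix $n\ge1$, $\Lambda\ge1$ and $0<r\le\frac12$. Let $\cG=r\bbz^n\cap[-8,8]^n$, and let $\gamma_r$ be the centered Gaussian density on $\bbr^n$ with covariance $r^2\Id$. For $b\in[0,\infty)^{\cG}$, we define
\begin{gather*}
\psi_b(y):=\max_{k\in\cG}\Big(k\cdot y-\frac{|k|^2}2-b_k\Big),\qquad\Psi_b:=\gamma_r*\psi_b,\\
\Pi(b):=r^n\sum_{k\in\cG}\Big(\Lambda b_k+\frac{b_k^2}2\Big).
\end{gather*}
We call a nonnegative measure $\mu$ on $\bbr^n$ \emph{admissible} if it has mass at most one and is supported in $\{|y|\le4\}$. For such $\mu$, the function
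\begin{equation}\label{B-1}
F_\mu(b):=\int(\Psi_b-\Psi_0)\dd\mu+\Pi(b)
\end{equation}
is strongly convex on $[0,\infty)^{\cG}$. Let $b(\mu)$ be its minimizer. We write $\|\mu\|_*$ for the supremum of $\int f\dd\mu$ over all $f$ with $|f|\le1$ and Lipschitz constant at most one.
\begin{lemma}\label{L2.4}
There is $\Lambda_0(n)$ such that the following assertions hold for $\Lambda\ge\Lambda_0$, with constants depending only on $n$ and $\Lambda$. Let $\mu,\mu'$ be admissible, $b=b(\mu)$ and $b'=b(\mu')$.
\begin{enumerate}
\item The function $\Psi_b$ is convex. On $\{|y|\le4\}$,
\begin{gather*}
|\Psi_b|+\Pi(b)+|D^2\Psi_0|\le C,\qquad|D^l\Psi_b|\le Cr^{1-l}\quad(l=1,2,3),\\
|D^l(\Psi_b-\Psi_{b'})|+|\Pi(b)-\Pi(b')|\le Cr^{-l}|b-b'|_\infty\quad(l=0,1,2).
\end{gather*}
\item $|b-b'|_\infty\le Cr^{-n-1}\|\mu-\mu'\|_*$.
\item If $\|\gamma_r*\mu\|_\infty\le\Lambda$, then $b=0$.
\item If $|y_0|\le4$ and $\mu(B(y_0,10r))\ge\vartheta r^n$ with $\vartheta\ge C$, then $\Delta\Psi_b(y_0)\ge c\vartheta^{1/n}$.
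\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app-A}.
\end{proof}

\section{Description of main results}\label{sec:3}
In this section, we state our assumptions, recall the closest earlier results and present the main theorems.

\subsection{A framework for blow-up}
Our framework $(\cF)$ consists of two conditions.
\begin{itemize}
\item $(\cF1)$ (Exponent): $p=1+4/m$ with an integer $1\le m\le d-1$.
\item $(\cF2)$ (Domain): There is a smooth vector field $h$ on $\overline\Omega$ such that $h\cdot\nu\ge0$ on $\partial\Omega$, and the sum of the $d-m$ smallest eigenvalues of $S_h$ is positive at every point of $\overline\Omega$.
\end{itemize}
A domain which is star-shaped about the origin satisfies $(\cF2)$ with $h=x$. Multipliers with $S_h>0$ are classical in the decay theory of waves \cite{MRS}. The next proposition gives many more examples. Principal curvatures are signed so that those of a ball are positive.
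\begin{proposition}\label{P3.1}
Condition $(\cF2)$ holds in each of the following cases.
\begin{enumerate}
\item $\Omega$ is simply connected, and at most one principal curvature is negative at each point of $\partial\Omega$.
\item At each point of $\partial\Omega$, the sum of the $d-m$ smallest principal curvatures is nonnegative.
\end{enumerate}
\end{proposition}
\begin{proof}
See Appendix \ref{app-B}.
\end{proof}

\subsection{Previous results}
The following results are recalled for comparison. They are not used in our proofs.
\begin{theorem}\label{T3.1}
\begin{enumerate}
\item \emph{\cite{Ka}} Let $\Omega$ be smooth, bounded and star-shaped, and let $p\ge1+4/d$. Then no $H^2$ solution to \eqref{A-1} with negative energy is global.
\item \emph{\cite{Ya,LY}} Let $\Omega=\bbr^d$ and $1+4/d<p\le1+4/(d-1)$. Then every nonzero $H^1$ solution with $E\le0$ blows up in finite time.
\end{enumerate}
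\end{theorem}

\subsection{Main results}
Our first theorem answers (Q1).
\begin{theorem}\label{T3.2}
Suppose that $(\cF1)$--$(\cF2)$ hold. There is $C=C(\Omega,p)$ such that, if $u$ is an energy solution to \eqref{A-1} on $[0,T)$ with mass $M$ and
\begin{equation}\label{C-1}
E(u_0)\le-C(1+M)^{6(m+2)},
\end{equation}
then $T\le C\sqrt{M/|E(u_0)|}$. In particular, the mass--energy criterion holds.
\end{theorem}
\begin{proof}
The proof occupies Section \ref{sec:4}. We outline it here.
\begin{itemize}
\item \textbf{Step A} (Multiplier): We build $\xi=h+\nabla a$ from the coarse scales to the fine ones. A matrix $W$ records how far $S_\xi$ is from $\Id$. Each scale uses only a small fraction of $W$, so that $S_\xi\le(1+\eps)\Id$ (Lemma \ref{L4.1}).
\item \textbf{Step B} (Concentration set): At a point of concentration, the mass has dimension less than $d-m+1$ at a positive proportion of the scales. This exhausts $W$ in $m$ directions, and $(\cF2)$ gives $\dv\xi>m$ with a fixed margin (Lemma \ref{L4.2}).
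\item \textbf{Step C} (Errors): The third derivatives of $a$ are controlled by Lemma \ref{L2.3}. The main part of the time derivative has a good sign, and the rest is summable (Lemma \ref{L4.3} and Proposition \ref{P4.1}).
\item \textbf{Step D} (Riccati inequality): The quantity $\int\xi\cdot J$ cannot remain finite beyond the stated time.\qedhere
\end{itemize}
\end{proof}
For $d\le3$ and $p\in\{3,5\}$, the nonlinearity is locally Lipschitz on the algebra $H^2\cap H^1_0$. By \cite{Se}, each datum in this space has a unique maximal solution, and its $H^2$ norm tends to infinity if the lifespan is finite. This solution conserves energy and is an energy solution. Theorem \ref{T3.2} and Proposition \ref{P3.1} thus give the following.
\begin{corollary}\label{C3.1}
Let $\Omega$ be smooth and bounded, and suppose that one of the following holds.
\begin{enumerate}
\item $d=2$, $p=5$, and $\Omega$ is simply connected.
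\item $d=3$, $p=3$, and $\Omega$ is simply connected, with at most one negative principal curvature at each boundary point. This includes simply connected mean convex domains.
\item $d=3$, $p=5$, and $\Omega$ is mean convex.
\end{enumerate}
Then every $u_0\in H^2\cap H^1_0$ satisfying \eqref{C-1} generates a solution which blows up in finite time.
\end{corollary}

Our second theorem answers (Q2). Let $w$ be a smooth, positive, even, $1$-periodic function with $w(0)=1$ and $w''(0)<0$. We equip $\bbt^d=(\bbr/\bbz)^d$ with the metric
\[
g_w=\mathrm dx_1^2+\cdots+\mathrm dx_{d-1}^2+w(x_1)^2\mathrm dx_d^2.
\]
It can be chosen arbitrarily close to the flat metric in $C^\infty$. Let $Q$ be the positive radial ground state of $-\Delta Q+Q=Q^p$ in $\bbr^m$.
\begin{theorem}\label{T3.3}
Suppose that $(\cF1)$ holds. For all large $\omega$, the equation $i\partial_tu+\Delta_{g_w}u+|u|^{p-1}u=0$ on $\bbt^d$ has a smooth solution $u=e^{i\omega t}\phi_\omega$ such that
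\[
\lim_{\omega\to\infty}M(\phi_\omega)=2\|Q\|^2_{L^2(\bbr^m)},\qquad-E(\phi_\omega)\asymp(\log\omega)^2.
\]
Thus the mass--energy criterion fails on $(\bbt^d,g_w)$.
\end{theorem}
\begin{proof}
See Section \ref{sec:5}.
\end{proof}

\subsection{Comments on previous and main results}
\begin{enumerate}
\item With a fixed multiplier $\xi$, the classical argument needs $S_\xi\le\Id$ and $\dv\xi\ge m$ throughout $\Omega$. This is a quantitative restriction on the domain, whereas $(\cF2)$ is only a sign condition. In exchange, our energy level depends on the mass. Data satisfying \eqref{C-1} exist for every mass, as one sees by concentrating a bump.
\item The idea of a multiplier which follows the mass, and whose time derivative has a sign for variational reasons, is due to Yang \cite{Ya}; see also \cite{LY}. Their multiplier is built from one-dimensional marginals. Its amplitude grows with the mass, and it has no sign on a boundary. Ours is local and has arbitrarily small amplitude for every mass. Transport potentials also serve as multipliers in Serre's compensated integrability \cite{Sr}.
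\item The standing waves of Theorem \ref{T3.3} consist of two nearby parallel filaments. They are obtained by the reduction method for clustered peaks of Kang and Wei \cite{KW}. The new point is the divergence of their energy.
\item Theorem \ref{T3.3} concerns curved manifolds. It does not show that $(\cF2)$ is necessary for Euclidean domains, and we do not claim this.
\end{enumerate}

\section{Emergence of blow-up}\label{sec:4}
In this section, we prove Theorem \ref{T3.2}. We fix an energy solution $u$.

\subsection{Construction of the multiplier}
Adding to $h$ a small multiple of a smooth extension of $\nu$, we may assume that $h\cdot\nu>0$ on $\partial\Omega$. We extend $h$ to a compactly supported field on $\bbr^d$ and rescale it so that $|S_h|\le\frac12$. By $(\cF2)$, there is $c_0>0$ such that on $\overline\Omega$
\begin{equation}\label{D-1}
\tr S_h\ge c_0,\qquad\tr(S_h|_V)\ge c_0\quad\text{for every subspace $V$ of dimension $d-m$}.
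\end{equation}

\subsubsection{Parameters}
We set $c_1=(p-1)c_0/8$ and $c_2=4+4c_1$. We fix $\eps\in(0,\frac14)$ with
\begin{equation}\label{D-2}
6d\eps\le c_0,\qquad(5+c_2)\eps\le c_1.
\end{equation}
Next, we put
\[
n=d-m+1,\quad\delta=\frac1{3n},\quad\kappa=\frac1{4(n+4)},\quad s_0=2^{-d}\Big(\frac\eps4\Big)^n.
\]
Note that $2\le n\le d$. We fix $\Lambda\ge\max\{\Lambda_0,C_ds_0^{-n}+2\}$, where $C_d$ is the dimensional constant appearing in the proof of Lemma \ref{L4.3}. For $j\ge j_0$, we define
\[
L_j=j^\kappa,\quad\tau_j=j^{-1-\kappa\delta/2},\quad\sigma_j=\tau_jL_j^{n+4},\quad R_{j_0}=\frac1{j_0},\quad R_{j+1}=\frac{R_j}{L_j}.
\]
The integer $j_0$ will be taken large, depending only on the preceding choices. In Lemmas \ref{L4.1}--\ref{L4.3} and Proposition \ref{P4.1}, the constants $C,c$ do not depend on $j_0$, on $u$, or on the last level $N$ introduced below. In particular $L_j\ge10$, so that $R_j\le1/j$ and
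\begin{equation}\label{D-3}
\sum_j\tau_j<\infty,\qquad\sigma_j\le j^{-3/4},\qquad\sum_{i<j}\sigma_i\frac{R_j}{R_i}\le Cj^{-3/4}.
\end{equation}

\subsubsection{Cells}
Let $\chi$ and $\zeta$ be smooth radial cutoffs with values in $[0,1]$. We take $\chi=1$ on $B(0,1)$ with support in $B(0,2)$, and $\zeta=1$ on $B(0,3)$ with support in $B(0,4)$. With $\tilde\chi=\zeta^6$,
\begin{equation}\label{D-4}
|D^l\chi|+|D^l\tilde\chi|\le C\tilde\chi^{1/2},\qquad0\le l\le3.
\end{equation}
A \emph{cell of level $j$} is a pair $\alpha=(z,I)$. Here $z\in(R_j/d)\bbz^d$ lies within distance $R_j$ of $\Omega$, and $I\subset\{1,\ldots,d\}$ has $n$ elements. Let $\cC_j$ be the finite set of these cells. The balls $B(z,4R_j)$ have bounded overlap. In the cell $\alpha$, we write $y=(x-z)/R_j$ and
\[
\fm_\alpha(t):=\int\tilde\chi(y)\rho(t,x)\dd x+R_j^d,\qquad K_\alpha(t):=\int_{B(z,4R_j)}|\nabla u(t)|^2.
\]
Let $B$ be an $n\times d$ matrix with $|B|\le2$. We denote by $\mu_\alpha(t,B)$ the image of the measure $\fm_\alpha^{-1}\chi(y)\rho\dd x$ under $x\mapsto By$. It is admissible. We apply Lemma \ref{L2.4} with $r=1/L_j$, and we set
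\[
\varphi(y;B,b):=\chi(y)(\Psi_b-\Psi_0)(By)+\tilde\chi(y)\Pi(b).
\]
By \eqref{B-1}, $b(\mu_\alpha(t,B))$ is the minimizer of
\begin{equation}\label{D-5}
b\longmapsto\int\varphi(y;B,b)\rho(t,x)\dd x+R_j^d\,\Pi(b).
\end{equation}
Finally, let $\theta(B)\in[0,1]$ be a Lipschitz function of the smallest singular value of $B$. We require $\theta=0$ when this value is at most $s_0/2$, and $\theta=1$ when it is at least $s_0$.

\subsubsection{Recursion}
We start from $W_{j_0-1}:=\Id-S_h$. Suppose that the symmetric matrix field $W_{j-1}(t,x)$ is defined and $0\le W_{j-1}\le2\Id$. Let $\pi_I$ be the projection on the coordinates in $I$. For $\alpha=(z,I)\in\cC_j$, we put
\begin{align*}
B_\alpha&:=\pi_IW_{j-1}(t,z),\qquad b_\alpha:=b(\mu_\alpha(t,B_\alpha)),\\
a_\alpha&:=\tau_jR_j^2\,\theta(B_\alpha)\,\varphi(y;B_\alpha,b_\alpha),\\
T_\alpha&:=\tau_j\theta(B_\alpha)\chi(y)\,B_\alpha^\top D^2\Psi_{b_\alpha}(B_\alpha y)B_\alpha\ \ge0.
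\end{align*}
We then define
\begin{equation}\label{D-6}
W_j:=W_{j-1}+\tau_j\Id-\sum_{\alpha\in\cC_j}T_\alpha.
\end{equation}
For an integer $N>j_0$, the multiplier is
\[
\xi:=h+\nabla a,\qquad a:=\sum_{j=j_0}^N\sum_{\alpha\in\cC_j}a_\alpha.
\]
Lemma \ref{L2.4}~(1) and \eqref{D-4} give, for $\alpha\in\cC_j$,
\begin{gather}
|\nabla a_\alpha|\le C\tau_jR_j,\quad|D^2a_\alpha-T_\alpha|\le C\tau_j,\quad|D^3a_\alpha|\le C\frac{\tau_jL_j^2}{R_j}\tilde\chi^{1/2},\label{D-7}\\
T_\alpha\le C\tau_jL_jB_\alpha^\top B_\alpha,\qquad|\nabla T_\alpha|\le C\frac{\sigma_j}{R_j}.\label{D-8}
\end{gather}

\subsection{Preparatory lemmas}
We first check that the recursion can be continued.
\begin{lemma}\label{L4.1}
If $j_0$ is large, the following assertions hold.
\begin{enumerate}
\item $0\le W_j\le2\Id$ for all $j$. The oscillation of $W_{j-1}$ on any ball of radius $2R_j$ is at most $Cj^{-3/4}$.
\item $|S_\xi-(\Id-W_N)|\le\eps$ and $S_h-\eps\Id\le S_\xi\le(1+\eps)\Id$.
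\item $|\xi|\le C$, and $\xi\cdot\nu\ge0$ on $\partial\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We argue by induction on $j$. By \eqref{D-8} and \eqref{D-3}, the oscillation of $W_{j-1}$ is at most
\[
CR_j+C\sum_{i<j}\sigma_i\frac{R_j}{R_i}\le Cj^{-3/4}.
\]
Moreover, $B_\alpha^\top B_\alpha\le W_{j-1}(z)^2\le2W_{j-1}(z)$. Therefore, for large $j_0$,
\[
\sum_{\alpha\in\cC_j}T_\alpha(x)\le C\tau_jL_j\big(W_{j-1}(x)+Cj^{-3/4}\Id\big)\le W_{j-1}(x)+\tau_j\Id.
\]
Thus $W_j\ge0$. Also $W_j\le(\frac32+\sum_i\tau_i)\Id\le2\Id$.

(2) By \eqref{D-6} and \eqref{D-7}, both $S_\xi$ and $\Id-W_N$ differ from $S_h+\sum_\alpha T_\alpha$ by at most $C\sum_{j\ge j_0}\tau_j$. This quantity is at most $\eps/2$ for large $j_0$. Now use $T_\alpha\ge0$ and $W_N\ge0$.

(3) We have $|\nabla a|\le C\sum_{j\ge j_0}\tau_jR_j$, which is less than $\min_{\partial\Omega}h\cdot\nu$ for large $j_0$.
\end{proof}

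Let $\varrho_0:=c_*(1+M)^{-6}$, where $c_*\in(0,1]$ will be chosen after $j_0$. We define
\[
\cN_N(t):=\Big\{x\in\Omega:\ \int_{B(x,\varrho)}\rho(t)\le\varrho^{n-2/3}\ \text{ for all }R_N\le\varrho\le\varrho_0\Big\}.
\]
Since $n-\frac23=d-m+\frac13$, these sets decrease to the set $\cN(t)$ of Lemma \ref{L2.2} as $N\to\infty$.
\begin{lemma}[Divergence on the concentration set]\label{L4.2}
If $j_0$ is large and $c_*=c_*(j_0)$ is small, then
\[
\dv\xi\ge0\quad\text{on }\Omega,\qquad\dv\xi\ge m+\frac{c_0}2\quad\text{on }\Omega\setminus\cN_N(t).
\]
\end{lemma}
\begin{proof}
The first inequality follows from Lemma \ref{L4.1}~(2), \eqref{D-1} and \eqref{D-2}. For the second, fix $x\in\Omega\setminus\cN_N(t)$. Choose $\varrho\in[R_N,\varrho_0]$ with $\int_{B(x,\varrho)}\rho>\varrho^{n-2/3}$. Let $i\le N$ be the largest index with $R_i\ge\varrho$. Note that $i$ is as large as we wish when $c_*$ is small. We put
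\[
D=n-\frac13,\qquad e_j:=\int_{B(x,5R_j)}\rho+R_j^d.
\]
We call a level $j\in[j_0,i-1]$ \emph{heavy} if $e_{j+1}\ge L_j^{-D}e_j$. Let $H$ be the number of heavy levels.

\medskip
\noindent$\bullet$ Step A (Many levels are heavy): The sequence $e_j$ decreases, $e_{j_0}\le1+M$, and $R_i<L_i\varrho$. Multiplying the ratios $e_{j+1}/e_j$ gives
\[
\varrho^{n-2/3}\le e_i\le(1+M)(j_0R_i)^DL_i^{DH}\le(1+M)j_0^D\varrho^DL_i^{D(H+1)}.
\]
If $c_*^{1/6}j_0^D\le1$, then $(1+M)j_0^D\le\varrho^{-1/6}$. Hence $\varrho^{-1/6}\le L_i^{D(H+1)}$. For large $i$, we also have
\[
\varrho^{-1}\ge R_i^{-1}\ge\prod_{i/2\le j<i}L_j\ge L_i^{i/4}.
\]
It follows that $H\ge ci$.

\medskip
\noindent$\bullet$ Step B (Gain at a heavy level): Let $j$ be heavy, and suppose that $W_{j-1}(x)$ has at least $n$ eigenvalues $\ge\eps$. Choose a lattice point $z$ of level $j$ with $|x-z|\le R_j/2$. By Lemma \ref{L4.1}~(1), $W_{j-1}(z)$ has at least $n$ eigenvalues $\ge\eps/2$. So the principal minors of order $n$ of $W_{j-1}(z)^2$ have sum at least $(\eps/2)^{2n}$. For some $\alpha=(z,I)$, we thus have
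\[
\det(B_\alpha B_\alpha^\top)\ge2^{-d}(\eps/2)^{2n}.
\]
Since $|B_\alpha|\le2$, all singular values of $B_\alpha$ are at least $s_0$, and $\theta(B_\alpha)=1$.

Next, $\fm_\alpha\le e_j$ and $d>D$. As the level is heavy,
\[
\int_{B(x,5R_{j+1})}\rho\ge(L_j^{-D}-L_j^{-d})e_j\ge\frac12L_j^{-D}\fm_\alpha.
\]
On this ball $\chi=1$, and its image lies in the ball of radius $10/L_j$ about $B_\alpha(x-z)/R_j$. Lemma \ref{L2.4}~(4) applies with $\vartheta=\frac12L_j^{1/3}$. We obtain
\[
\tr T_\alpha(x)\ge\tau_js_0^2\,\Delta\Psi_{b_\alpha}\big(B_\alpha(x-z)/R_j\big)\ge c\tau_jL_j^\delta=cj^{-1+\kappa\delta/2}.
\]

\noindent$\bullet$ Step C (Conclusion): Suppose that the eigenvalue assumption of Step B holds at every heavy level. Taking traces in \eqref{D-6} gives
\[
0\le\tr W_N(x)\le2d-cHi^{-1+\kappa\delta/2}\le2d-ci^{\kappa\delta/2}.
\]
This is impossible for large $i$. Hence some $W_{j-1}(x)$ has at least $d-n+1=m$ eigenvalues below $\eps$. Let $V$ be spanned by $m$ corresponding eigenvectors. By \eqref{D-6}, $W_N(x)\le2\eps\Id$ as a quadratic form on $V$. Lemma \ref{L4.1}~(2) and \eqref{D-1} now give
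\[
\dv\xi(x)=\tr(S_\xi|_V)+\tr(S_\xi|_{V^\perp})\ge m(1-3\eps)+c_0-(d-m)\eps.
\]
By \eqref{D-2}, the right-hand side is at least $m+c_0/2$.
\end{proof}

\begin{lemma}[Third derivatives]\label{L4.3}
If $j_0$ is large, then
\[
\int|\nabla\dv\xi|\,|u|\,|\nabla u|\le2\eps K+CM.
\]
\end{lemma}
\begin{proof}
The contribution of $h$ is at most $\eps K+CM$. For the rest, we claim that
\begin{equation}\label{D-9}
a_\alpha\not\equiv0\quad\Longrightarrow\quad\fm_\alpha\le L_j^n\beta(z,R_j)^2,\qquad\alpha=(z,I)\in\cC_j.
\end{equation}
Suppose that $\theta(B_\alpha)\ne0$ and $\beta(z,R_j)^2<r^n\fm_\alpha$, where $r=1/L_j$. Let $\ell$ be the orthogonal projection of $u$ on the affine functions in $L^2(B(z,2R_j))$. Its squared norm is at most $\fm_\alpha$. By equivalence of norms, $|\ell|^2\le C\fm_\alpha R_j^{-d}$ on this ball, with a dimensional constant.

Since $\rho\le2|\ell|^2+2|u-\ell|^2$, the measure $\mu_\alpha(t,B_\alpha)$ is bounded by a sum of two measures. The first has density at most $C_ds_0^{-n}$, because the singular values of $B_\alpha$ exceed $s_0/2$. The second has mass at most $2r^n$. Therefore
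\[
\|\gamma_r*\mu_\alpha\|_\infty\le C_ds_0^{-n}+2\le\Lambda.
\]
By Lemma \ref{L2.4}~(3), $b_\alpha=0$, and so $a_\alpha\equiv0$. This proves \eqref{D-9}.

Now \eqref{D-7}, \eqref{D-9}, the Cauchy--Schwarz inequality and Lemma \ref{L2.3} give
\begin{align*}
\int|\nabla\Delta a|\,|u|\,|\nabla u|&\le C\sum_j\frac{\tau_jL_j^2}{R_j}\sum_{\alpha\in\cC_j,\ a_\alpha\not\equiv0}(\fm_\alpha K_\alpha)^{1/2}\\
&\le C\sum_j\sigma_j\Big(R_j^{-2}\sum_z\beta(z,R_j)^2\Big)^{1/2}K^{1/2}\le C\Big(\sum_{j\ge j_0}\sigma_j^2\Big)^{1/2}K.
\end{align*}
By \eqref{D-3}, this is at most $\eps K$ for large $j_0$.
\end{proof}

\subsection{Time dependence of the multiplier}
\begin{proposition}\label{P4.1}
The map $t\mapsto\xi(t)$ is locally Lipschitz with values in $L^\infty$. If $j_0$ is large, then for every $t$,
\[
\limsup_{t'\downarrow t}\frac1{t'-t}\int\big(\xi(t')-\xi(t)\big)\cdot J(t)\le\eps K(t).
\]
\end{proposition}
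\begin{proof}
By the \emph{speed} of a function $f$ at $t$, we mean $\limsup_{t'\downarrow t}|f(t')-f(t)|/(t'-t)$. Let $v_\alpha$ be the speed of $B_\alpha$.

\medskip
\noindent$\bullet$ Step A (One cell): Let $\alpha\in\cC_j$. By \eqref{D-4} and the Cauchy--Schwarz inequality, for each test function $f$ in the definition of $\|\cdot\|_*$,
\[
\int\Big(\big|\nabla_x[\chi(y)f(By)]\big|+|\nabla_x\tilde\chi(y)|\Big)|J|\le CR_j^{-1}(\fm_\alpha K_\alpha)^{1/2}.
\]
Lemma \ref{L2.1}~(1), applied to the numerator and the denominator of $\int f\dd\mu_\alpha$, gives
\[
\|\mu_\alpha(t',B)-\mu_\alpha(t,B)\|_*\le\frac C{R_j}\int_t^{t'}\Big(\frac{K_\alpha}{\fm_\alpha}\Big)^{1/2}\dd s.
\]
Also $\|\mu_\alpha(t,B)-\mu_\alpha(t,B')\|_*\le2|B-B'|$. By Lemma \ref{L2.4}~(1)--(2) and induction on $j$, the quantities $B_\alpha$, $b_\alpha$, $T_\alpha$ and $\nabla a_\alpha$ are locally Lipschitz in time, uniformly in $x$. Moreover, the speed of $T_\alpha(x)$ is at most
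\begin{equation}\label{D-10}
C\sigma_j\Big(R_j^{-1}(K_\alpha/\fm_\alpha)^{1/2}+v_\alpha\Big)\mathbf 1_{\{|x-z|\le2R_j\}}.
\end{equation}

\noindent$\bullet$ Step B (Interaction between levels): We set
\[
X_j:=R_j\Big(\sum_{\alpha\in\cC_j}v_\alpha^2\fm_\alpha\Big)^{1/2}.
\]
Let $i<j$ and $\alpha=(z,I)\in\cC_i$. Consider the cells $\alpha'=(z',I')\in\cC_j$ with $|z'-z|\le2R_i$. There are at most $C(R_i/R_j)^d$ of them. Their balls $B(z',4R_j)$ have bounded overlap and lie in $B(z,3R_i)$. Hence
\[
\sum_{\alpha'}\fm_{\alpha'}\le C\fm_\alpha.
\]
By \eqref{D-6}, $v_{\alpha'}$ is at most the sum of the speeds of $T_\alpha(z')$ over all cells $\alpha$ of earlier levels. We use \eqref{D-10}, Minkowski's inequality in $i$, and bounded overlap within each level, to find
\begin{align*}
X_j&\le C\sum_{i<j}\sigma_iR_j\Big(\sum_{\alpha\in\cC_i}\Big(\frac{K_\alpha}{R_i^2\fm_\alpha}+v_\alpha^2\Big)\fm_\alpha\Big)^{1/2}\\
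&\le C\sum_{i<j}\sigma_i\frac{R_j}{R_i}\big(K^{1/2}+X_i\big).
\end{align*}
If $X_i\le K^{1/2}$ for $i<j$, then \eqref{D-3} gives
\begin{equation}\label{D-11}
X_j\le Cj^{-3/4}K^{1/2}\le K^{1/2}.
\end{equation}
Since $X_{j_0}=0$, this holds for all $j$ by induction.

\medskip
\noindent$\bullet$ Step C (Splitting the increment): Fix $\alpha\in\cC_j$. Let $B,b$ be the values of $B_\alpha,b_\alpha$ at time $t$, and let $B',b'$ be their values at time $t'$. Put $b^*=b(\mu_\alpha(t',B))$. Then
\[
a_\alpha(t')-a_\alpha(t)=\tau_jR_j^2\big(\theta(B)f_1+f_2\big),
\]
where
\[
f_1=\varphi(y;B,b^*)-\varphi(y;B,b),\qquad f_2=\theta(B')\varphi(y;B',b')-\theta(B)\varphi(y;B,b^*).
\]

\noindent$\diamond$ Case 1 (Estimate of $f_1$): The vectors $b$ and $b^*$ minimize \eqref{D-5} at the times $t$ and $t'$, with the same matrix $B$. Hence
\[
\int f_1\rho(t')\le R_j^d\big(\Pi(b)-\Pi(b^*)\big)\le\int f_1\rho(t).
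\]
By Lemma \ref{L2.1}~(1), $\int_t^{t'}\int\nabla f_1\cdot J(s)\dd x\dd s\le0$. Now $\|\nabla f_1\|_\infty=O(t'-t)$, and $J$ is continuous with values in $L^1$. Therefore
\[
\int\nabla f_1\cdot J(t)\le o(t'-t).
\]
There are finitely many cells, so these terms contribute at most zero to the upper limit.

\noindent$\diamond$ Case 2 (Estimate of $f_2$): By Lemma \ref{L2.4}~(2), $|b'-b^*|_\infty\le CL_j^{n+1}|B'-B|$. Lemma \ref{L2.4}~(1) and \eqref{D-4} then give
\[
\tau_jR_j^2|\nabla_xf_2|\le C\sigma_jR_j|B'-B|\,\tilde\chi^{1/2}.
\]
By \eqref{D-11}, the contribution of all these terms to the upper limit is at most
\[
C\sum_j\sigma_jR_j\sum_{\alpha\in\cC_j}v_\alpha(\fm_\alpha K_\alpha)^{1/2}\le C\sum_j\sigma_jX_jK^{1/2}\le CK\sum_{j\ge j_0}j^{-3/2}.
\]
This is at most $\eps K$ for large $j_0$.
\end{proof}

\subsection{Proof of Theorem \ref{T3.2}}
We now fix $j_0$ and then $c_*$. From here on, constants depend only on $\Omega$ and $p$. The function
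\[
A(t):=\int\xi(t)\cdot J(t)
\]
is continuous, and $A^2\le CMK$. We write
\[
A(t')-A(t)=\int\xi(t)\cdot\big(J(t')-J(t)\big)+\int\big(\xi(t')-\xi(t)\big)\cdot J(t').
\]
We apply Lemma \ref{L2.1}~(2) to the fixed field $\xi(t)$. In the last term, replacing $J(t')$ by $J(t)$ costs $o(t'-t)$. Proposition \ref{P4.1} thus gives
\[
D^+A(t)\le\cV_{\xi(t)}(u(t))+\eps K(t).
\]
Note that $(p-1)(m+c_0/2)=c_2$. By Lemmas \ref{L4.1}--\ref{L4.3},
\[
D^+A\le(2+5\eps)K-\frac{c_2}{p+1}P+c_2\int_{\cN_N(t)}|u|^{p+1}+CM.
\]
We use $P/(p+1)\ge K/2-E(u_0)$, the identity $c_2/2=2+2c_1$, Lemma \ref{L2.2} and \eqref{D-2}. This yields
\[
D^+A\le-c_1K+c_2E(u_0)+C(1+M)^{6(m+2)}+\eta_N(t),
\]
where $\eta_N(t):=c_2\int_{\cN_N(t)\setminus\cN(t)}|u|^{p+1}$. We have $0\le\eta_N\le c_2P$, and $\eta_N(t)\to0$ for each $t$ as $N\to\infty$.

Assume \eqref{C-1} with a large constant, and put $A_0=\sqrt{M|E(u_0)|}$. Then
\[
D^+A\le-\frac cM(A^2+A_0^2)+\eta_N,\qquad\text{so}\qquad D^+\arctan\frac A{A_0}\le-\frac{cA_0}M+\frac{\eta_N}{A_0}.
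\]
The last right-hand side is locally bounded, and $\arctan(A/A_0)$ is continuous. We may therefore integrate, and for each $T'<T$ we get
\[
\frac{cA_0}MT'\le\pi+\frac1{A_0}\int_0^{T'}\eta_N\dd t.
\]
The constant $c$ does not depend on $N$. Letting $N\to\infty$ and then $T'\uparrow T$, we obtain $T\le C\sqrt{M/|E(u_0)|}$. \qed

\section{Failure of the criterion on curved tori}\label{sec:5}
In this section, we prove Theorem \ref{T3.3}. Here $\eps:=\omega^{-1/2}$ tends to zero, and $\lambda:=\log(1/\eps)$. We look for
\[
\phi_\omega=\eps^{-m/2}v(x_1/\eps,\ldots,x_m/\eps),
\]
with $v$ defined on $(\bbr/\eps^{-1}\bbz)^m$. We identify this torus with a cube centered at the origin and put $w_\eps(x)=w(\eps x_1)$. It suffices to find a nonzero critical point of
\[
I(v)=\int w_\eps\cL(v),\qquad\cL(v):=\frac12|\nabla v|^2+\frac12v^2-\frac{v_+^{p+1}}{p+1}.
\]
We work in the space of $H^1$ functions which are even in each variable, with the norm $\|v\|^2=\int w_\eps(|\nabla v|^2+v^2)$. By symmetry, a critical point in this space solves the Euler--Lagrange equation. Since $p$ is Sobolev subcritical in dimension $m$, a nonzero critical point is positive and smooth. Moreover,
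\begin{equation}\label{E-1}
M(\phi_\omega)=\int w_\eps v^2,\qquad\eps^2E(\phi_\omega)=\int w_\eps\Big(\frac{|\nabla v|^2}2-\frac{v^{p+1}}{p+1}\Big).
\end{equation}

We use the following known facts \cite{GNN,Kw,We}. First,
\[
Q(x)\asymp(1+|x|)^{-(m-1)/2}e^{-|x|},\qquad|\nabla Q|+|D^2Q|\le CQ.
\]
Second, the kernel of $-\Delta+1-pQ^{p-1}$ in $H^1(\bbr^m)$ is spanned by $\partial_1Q,\ldots,\partial_mQ$. We set $c_Q=\int\cL(Q)>0$ and $k_w=-w''(0)/2>0$.

\subsection{Preparatory estimates}
Let $\mathbf e_1$ be the first coordinate vector. For $\lambda/2\le s\le\lambda^2$, we define
\[
Q_\pm=Q(\cdot\mp s\mathbf e_1),\qquad U_s=\chi(16\eps x)(Q_++Q_-),\qquad q(s)=\int_{\bbr^m}Q_+^pQ_-.
\]
Here $\chi$ is a cutoff on $\bbr^m$ as in Section \ref{sec:4}. The decay of $Q$ gives
\[
cs^{-m}e^{-2s}\le q(s)\le Ce^{-2s}.
\]
We fix $\vartheta$ with $1<\vartheta<\min\{2,(p+1)/2\}$.
\begin{lemma}\label{L5.1}
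Uniformly in $s$, we have $\|I'(U_s)\|\le C(\eps^2s+e^{-\vartheta s})$ and
\begin{gather}
\int x_1^2\cL(U_s)=2c_Qs^2+O(1),\label{E-2}\\
I(U_s)=2c_Q-q(s)-2k_wc_Q\eps^2s^2+O(\eps^2+e^{-2\vartheta s}).\label{E-3}
\end{gather}
\end{lemma}
\begin{proof}
The cutoff causes errors of size $O(e^{-c/\eps})$, which we omit. For $a,b\ge0$,
\begin{gather*}
|(a+b)^p-a^p-b^p|\le C(ab)^{\vartheta/2}(a+b)^{p-\vartheta},\\
\big|(a+b)^{p+1}-a^{p+1}-b^{p+1}-(p+1)(a^pb+ab^p)\big|\le C(ab)^\vartheta(a+b)^{p+1-2\vartheta}.
\end{gather*}
We apply these with $a=Q_+$ and $b=Q_-$, noting that $Q_+Q_-\le Ce^{-2s}$. The first inequality and $|\nabla w_\eps|\le C\eps^2|x_1|$ give the bound for $I'(U_s)$. The second inequality and $\int(\nabla Q_+\cdot\nabla Q_-+Q_+Q_-)=q(s)$ give
\[
\int\cL(U_s)=2c_Q-q(s)+O(e^{-2\vartheta s}).
\]
The cross terms in \eqref{E-2} are $O(s^Ce^{-2s})$, and $Q$ is even. This proves \eqref{E-2}. Finally, \eqref{E-3} follows from $w_\eps=1-k_w\eps^2x_1^2+O(\eps^4x_1^4)$ and $\eps^4s^4\le\eps^2$.
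\end{proof}

\begin{lemma}[Reduction]\label{L5.2}
For small $\eps$, there is a $C^1$ map $s\mapsto f_s$ with
\[
\|f_s\|\le C(\eps^2s+e^{-\vartheta s})
\]
and the following property. The function $\tilde I(s):=I(U_s+f_s)$ satisfies
\begin{equation}\label{E-4}
\tilde I(s)=2c_Q-(1+o(1))\big(q(s)+2k_wc_Q\eps^2s^2\big)
\end{equation}
uniformly in $s$, and $\tilde I'(s)=0$ implies $I'(U_s+f_s)=0$.
\end{lemma}
\begin{proof}
Let $Z_s=\partial_sU_s$, whose norm is bounded above and below. We claim that the compression of $I''(U_s)$ to $Z_s^\perp$ has a uniformly bounded inverse. It is the identity plus a compact operator, so a uniform lower bound suffices.

If this bound fails, there are $\eps\to0$ and unit vectors $f\perp Z_s$ on which the compression tends to zero. After translation by $s\mathbf e_1$, a subsequence converges weakly on bounded sets to some $f_\infty\in H^1(\bbr^m)$. This limit is even in $x_2,\ldots,x_m$ and is $H^1$-orthogonal to $\partial_1Q$. For some constant $t$, it satisfies
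\[
(-\Delta+1-pQ^{p-1})f_\infty=t(-\Delta+1)\partial_1Q.
\]
Testing with $\partial_1Q$ gives $t=0$. The description of the kernel then gives $f_\infty=0$. By symmetry and local compactness, $\int U_s^{p-1}f^2\to0$. Hence $1=\|f\|^2=I''(U_s)[f,f]+o(1)\to0$, a contradiction.

The map $I''$ is uniformly continuous on bounded sets, uniformly in $\eps$. The contraction principle and the implicit function theorem give $f_s\perp Z_s$, of class $C^1$ in $s$, such that
\[
I'(U_s+f_s)=t_sZ_s,\qquad\|f_s\|\le C\|I'(U_s)\|.
\]
Thus $\tilde I(s)=I(U_s)+O(\|I'(U_s)\|^2)$, and \eqref{E-4} follows from Lemma \ref{L5.1}. Finally, differentiating $\langle f_s,Z_s\rangle=0$ gives
\[
\tilde I'(s)=t_s\big(\|Z_s\|^2-\langle f_s,\partial_sZ_s\rangle\big).
\]
The bracket is positive for small $\eps$, so $\tilde I'(s)=0$ forces $t_s=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T3.3}}
\noindent$\bullet$ Step A (Existence): By \eqref{E-4}, the difference $2c_Q-\tilde I(s)$ is at most $C\eps^2\lambda^2$ at $s=\lambda$. It is at least $c\eps\lambda^{-m}$ at $s=\lambda/2$, and at least $c\eps^2\lambda^4$ at $s=\lambda^2$. Hence $\tilde I$ attains its maximum at an interior point $s$, and $v=U_s+f_s$ is a critical point of $I$. At this point,
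\[
q(s)+\eps^2s^2\le C\eps^2\lambda^2.
\]
Therefore $s\asymp\lambda$ and $e^{-2s}\le C\eps^2\lambda^{m+2}$. Since $\vartheta>1$, we get $\|f_s\|=o(\eps)$. In particular, \eqref{E-1} gives $M(\phi_\omega)\to2\|Q\|_2^2$.

\medskip
\noindent$\bullet$ Step B (Energy): Testing the equation with $v$ and using $m(p-1)=4$, we find
\[
m\int w_\eps\cL(v)=\frac2{p+1}\int w_\eps v^{p+1}.
\]
Next, we test it with $X\cdot\nabla v$, where $X=\chi(8\eps x)\,x$. This gives
\[
\int w_\eps S_X\nabla v\cdot\nabla v=\int\dv(w_\eps X)\,\cL(v).
\]
The functions $\nabla X$ and $\dv(w_\eps X)$ are uniformly bounded. Where $X\ne x$, we have $v=f_s$. Combining the two identities with \eqref{E-1}, we obtain
\[
2\eps^2E(\phi_\omega)=\int\chi(8\eps x)\,x_1\partial_1w_\eps\,\cL(v)+O(\|f_s\|^2).
\]
Since $|x_1\partial_1w_\eps|\le C\min\{1,\eps^2x_1^2\}$, replacing $\cL(v)$ by $\cL(U_s)$ costs
\[
O\big(\eps^2s^2\|f_s\|+\|f_s\|^2\big)=o(\eps^2).
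\]
Finally, $x_1\partial_1w_\eps=-2k_w\eps^2x_1^2+O(\eps^4x_1^4)$. By \eqref{E-2},
\[
E(\phi_\omega)=-2k_wc_Qs^2+O(1).
\]
As $s\asymp\log\omega$, the proof is complete. \qed

\section{Conclusion}\label{sec:6}
We have studied the mass--energy criterion for the exponents $p=1+4/m$. It holds, with a polynomial energy level and an explicit lifespan bound, in every domain satisfying the sign condition $(\cF2)$. For the planar quintic equation, this covers all smooth bounded simply connected domains. On the other hand, the criterion fails for some metrics on the torus which are arbitrarily close to the flat one.

Several questions are not settled here. We do not decide the criterion for general Euclidean domains violating $(\cF2)$, such as planar domains with several holes. Nor do we decide it for the flat tori $\bbt^2$ and $\bbt^3$. Theorem \ref{T3.3} shows that a proof for flat tori and arbitrary mass could not be stable under perturbation of the metric. The exponent $6(m+2)$ in \eqref{C-1} has not been optimized.

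\appendix
\section{Proof of Lemma \ref{L2.4}}\label{app-A}
Let $\mu_r=\gamma_r*\mu$. Let $C_k(b)$ be the set where the index $k$ attains the maximum defining $\psi_b$. These sets cover $\bbr^n$ and overlap in null sets. Since $\int\Psi_b\dd\mu=\int\psi_b\dd\mu_r$, we have
\[
\partial_{b_k}F_\mu=-\mu_r(C_k(b))+r^n(\Lambda+b_k).
\]
Thus the minimizer is characterized by
\begin{equation}\label{X-1}
\mu_r(C_k(b))\le r^n(\Lambda+b_k),\quad\text{with equality if }b_k>0.
\end{equation}
We also use $15^n\le r^n\#\cG\le17^n$ and the Gaussian tail bound
\begin{equation}\label{X-2}
\mu_r(\{|y|\ge4+t\})\le2^{n/2}e^{-t^2/(4r^2)}.
\end{equation}

\noindent(1) If all $b_k$ were positive, \eqref{X-1} would give $\mu_r$ a mass greater than one. So $b_{k_0}=0$ for some $k_0$. Comparing the indices $k$ and $k_0$ shows that $b_k\le C(1+|y|)$ for $y\in C_k(b)$. If $b_k>0$, then $\mu_r(C_k(b))\ge r^n$. By \eqref{X-2}, $C_k(b)$ then meets a ball about the origin whose radius depends only on $n$. Hence
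\begin{equation}\label{X-3}
|b|_\infty\le C,\qquad\mu_r(C_k(b))\le Cr^n\quad\text{for all }k.
\end{equation}
The function $\psi_b$ is convex, $|\nabla\psi_b|\le8\sqrt n$, and $|\psi_b-\psi_{b'}|\le|b-b'|_\infty$. Together with \eqref{X-3}, this gives all the bounds except the one for $D^2\Psi_0$.

Now $\psi_0$ is a sum of functions of one variable. The second derivative of each is a sum of point masses of weight $r$, spaced at distance $r$. Its convolution with the Gaussian is uniformly bounded.

\medskip
\noindent(2) Strong convexity of $F_\mu$ and $F_{\mu'}$ gives
\[
r^n\sum_k|b_k-b_k'|^2\le\int(\Psi_{b'}-\Psi_b)\dd(\mu-\mu')\le Cr^{-1}|b-b'|_\infty\|\mu-\mu'\|_*.
\]

\noindent(3) Each $C_k(0)$ is either a cube of volume $r^n$ or a subset of $\{|y|\ge7\}$. In the first case, $\mu_r(C_k(0))\le\Lambda r^n$ by assumption. In the second, the same bound follows from \eqref{X-2} if $\Lambda_0$ is large. So $b=0$ satisfies \eqref{X-1}.

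\medskip
\noindent(4) Put $\varrho=11r$. Then $\mu_r(B(y_0,\varrho))\ge c\vartheta r^n$. By \eqref{X-3}, at least $c\vartheta$ of the sets $C_k(b)$ meet this ball. For large $\vartheta$, two of their indices satisfy $|k-k'|\ge cr\vartheta^{1/n}$. Choose points $y\in C_k(b)$ and $y'\in C_{k'}(b)$ in the ball.

Let $\tilde\psi$ be $\psi_b$ minus the affine function of index $k$. Then $\tilde\psi$ is convex and nonnegative, $\tilde\psi(y)=0$, and
\[
\tilde\psi(x)\ge(k'-k)\cdot(x-y').
\]
Consider the sphere $|x-y|=4\varrho$. On the cap where $(k'-k)\cdot(x-y)\ge3\varrho|k-k'|$, we have $\tilde\psi\ge\varrho|k-k'|$. By convexity, the outer radial derivative of $\tilde\psi$ is at least $\tilde\psi/(4\varrho)\ge0$ on the whole sphere. By the divergence theorem, the nonnegative measure $\Delta\psi_b$ gives mass at least $c|k-k'|r^{n-1}$ to the closed ball of radius $4\varrho$ about $y$. On this ball, $\gamma_r(y_0-\cdot)\ge cr^{-n}$. Therefore $\Delta\Psi_b(y_0)\ge c|k-k'|/r\ge c\vartheta^{1/n}$. \qed

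\section{Proof of Proposition \ref{P3.1}}\label{app-B}
Let $\mathsf d$ be the signed distance to $\partial\Omega$, negative inside. It is smooth on a collar $\{|\mathsf d|\le\delta_0\}$. Let $Y$ be a smooth compactly supported field equal to $\nabla\mathsf d$ there. If $\kappa_i$ are the principal curvatures of $\partial\Omega$, those of the level sets of $\mathsf d$ are $\kappa_i/(1+\mathsf d\kappa_i)$.

\medskip
\noindent(1) We use the theorem of Alexander, Berg and Bishop \cite{ABB}. It states that a Riemannian manifold with boundary has curvature at most zero in the sense of Alexandrov if the following sectional curvatures are nonpositive: those of the interior, and those of the boundary along tangent two-planes all of whose normal curvature vectors point outward.

For small $\delta>0$, the domain $\Omega'=\Omega\cup\{\mathsf d<2\delta\}$ is simply connected, and its boundary has at most one negative principal curvature at each point. If the second fundamental form is nonpositive on a tangent two-plane, it is therefore degenerate there. So the corresponding sectional curvature is zero. By \cite{ABB} and the Cartan--Hadamard theorem \cite[Theorem II.4.1]{BH}, $\overline{\Omega'}$ with its intrinsic metric is a CAT(0) space.

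Fix $x_0\in\Omega$, and let $f$ be the intrinsic distance from $x_0$ in $\overline{\Omega'}$. It is bounded uniformly in $\delta$. Straight segments in $\Omega'$ are geodesics, so the CAT(0) inequality gives $D^2(f^2/2)\ge\Id$ in distributions on $\Omega'$. We claim that
\begin{equation}\label{Y-1}
Y\cdot\nabla f\ge-C\sqrt\delta\quad\text{almost everywhere on }\{|\mathsf d|\le\delta\}.
\end{equation}
Let $x$ be a point of this set at which $f$ is differentiable. Let $\gamma$ be a shortest path from $x_0$ to $x$, parametrized by arclength. Let $\eta$ vanish before the last portion of length $\sqrt\delta$, and increase linearly from $0$ to $1$ along that portion. For small $t>0$, the path $\gamma-t\eta Y(\gamma)$ stays in $\overline{\Omega'}$ and ends at $x-tY(x)$. The derivative of its length at $t=0$ is
\[
-\int\eta'\,(\mathsf d\circ\gamma)'-\int\eta\,\gamma'\cdot\nabla Y(\gamma)\gamma'\le\frac{3\delta}{\sqrt\delta}+C\sqrt\delta.
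\]
Here we used $\mathsf d\le2\delta$ along $\gamma$ and $\mathsf d(x)\ge-\delta$. This proves \eqref{Y-1}.

Let $\phi$ be the mollification of $f^2/2$ at scale $\delta$. Then $D^2\phi\ge\Id$ on $\overline\Omega$. By \eqref{Y-1}, $\partial_\nu\phi\ge-C_1\sqrt\delta$ on $\partial\Omega$, with $C_1$ independent of $\delta$. The field $h=\nabla\phi+C_1\sqrt\delta\,Y$ satisfies $h\cdot\nu\ge0$, and $S_h>0$ for small $\delta$.

\medskip
\noindent(2) Define $\psi(t)=\exp\big(C_1t-1/(t+\delta_0)\big)$ for $t>-\delta_0$, and $\psi(t)=0$ otherwise. Then $\psi$ is smooth and $\psi'\ge C_1\psi$. We put
\[
h=x+C_2\psi(\mathsf d)\nabla\mathsf d.
\]
The symmetric gradient of $\psi(\mathsf d)\nabla\mathsf d$ has the eigenvalues $\psi'$ and $\psi\kappa_i/(1+\mathsf d\kappa_i)$. Inside $\Omega$, we have $\kappa_i/(1+\mathsf d\kappa_i)\ge\kappa_i$. If $C_1\ge d\max|\kappa_i|$, every sum of $d-m$ of these eigenvalues is thus nonnegative. Hence the corresponding sums for $S_h$ are at least $d-m$. Finally, $h\cdot\nu\ge0$ when $C_2$ is large. \qed

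\end{document}
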